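\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tab}{\operatorname{tab}}
\newcommand{\Tower}{\textsc{Tower}}

\begin{document}

\title{The Theory of Finite Fields is \Tower-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ax proved in 1968 that the first-order theory of finite fields is decidable,
and Fried and Sacerdote later gave a primitive recursive procedure. We settle
the question of whether an elementary procedure exists: it does not.

First, we show that deciding sentences of length $n$ takes time given by a tower
of exponentials of height $\Omega(n)$. The bound is unconditional, and it also
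holds for pseudofinite fields and in each fixed positive characteristic. The
proof adapts a construction that Lampis used for MSO logic on paths, in which
every level of a recursively defined formula gains one exponential. Second, we
show that a sentence which holds in some finite field holds in one whose size is
a tower of height $O(n)$. Hence the theory is \Tower-complete, and the height of
the tower is determined up to a constant factor.
\end{abstract}

\section{Introduction}

One of the classical results of the model theory of fields is Ax's theorem
\cite{Ax} that there is an algorithm which decides whether a first-order
sentence is true in all finite fields. The ideas behind it led to quantifier
elimination for finite fields \cite{Kiefe}, to uniform estimates for the sizes
of definable sets \cite{CDM}, and to the model theory of difference fields
\cite{CH99}.

Much less is known about the cost of the algorithm. Ax's argument gives no time
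bound. Fried and Sacerdote \cite{FS} introduced Galois stratification in order
to obtain a primitive recursive procedure, and their method was developed further
in \cite{FHJ,FJ}. This is far from the situation for algebraically closed
fields, where doubly exponential time suffices \cite{Heintz}. Compton and Henson
\cite{CH} list the complexity of the theory of finite fields among their open
problems. To our knowledge, neither an elementary algorithm nor a non-elementary
lower bound has been given since.

There are reasons to hope for an elementary algorithm. The standard
non-elementary lower bounds \cite{Stockmeyer,FG} write nested counters on
strings or trees. A finite field has no labels and no order, and it is
determined by its size. Moreover, a set defined by a fixed formula either has
bounded size or contains a constant fraction of the field \cite{CDM}.

However, Lampis \cite{Lampis} showed that an input which carries no information
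except its size can still force a tower of exponentials. He considered MSO logic
on uncolored paths. From a formula that handles sets of size $L$ he obtains one
that handles sets of size $L\cdot2^L$, by laying out all the $L$-bit numbers and
invoking the first formula a constant number of times. After $k$ rounds the
formula controls enough space to simulate a Turing machine for a number of steps
that is a tower of height about $k$.

We carry out this plan in finite fields. The obstacle is that there are no set
quantifiers with which to lay out the numbers. Our main observation is that in
characteristic $p$ the field supplies them: the $\F_p$-linear span of a definable
set is definable, at the price of three quantifiers. If $L$ independent elements
are regarded as digit positions, their span is the set of all $L$-digit numbers.
Division then turns these numbers into exponentially many new digit positions,
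and the process can be repeated.

Our first result, Theorem \ref{thm:lower}, is that the theory of finite fields
is \Tower-hard and needs a tower of linear height. The same holds for any class
of rings that contains infinitely many finite fields of one characteristic, or a
single pseudofinite field of positive characteristic. As consequences, the
constants in the theorem of \cite{CDM} are non-elementary, and so is the theory
of fields with a generic automorphism. Our second result, Theorem
\ref{thm:upper}, is a matching bound on the size of the smallest field that
satisfies a sentence. Together they give the complexity of the theory
(Corollary \ref{cor:main}).

Several ingredients are borrowed. That solvability of Artin--Schreier or Kummer
equations can encode arbitrary subsets of a finite set goes back to Duret
\cite{Duret}. The device that keeps our formulas of linear length appears in
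\cite{FR}, and the form of our reduction, which treats many theories at once,
follows \cite{CH}. The upper bound is a quantitative version of the arguments of
\cite{Ax,FS}, arranged so that each quantifier costs a fixed number of
exponentials.

\section{Preliminaries}

Formulas are first-order, in the language $\{+,-,\cdot,0,1\}$ of rings, with the
connectives $\neg,\land,\lor,\to$. They are written over a finite alphabet, and
$|\phi|$ is the length of $\phi$. The \emph{theory} of a class of rings is the
set of sentences true in all its members. A field is \emph{pseudofinite} if it
is infinite and satisfies the theory of finite fields. By compactness, a
sentence has a pseudofinite model (of characteristic $p$) if and only if it
holds in arbitrarily large finite fields (of characteristic $p$).

Let $\tow(0)=1$ and $\tow(k+1)=2^{\tow(k)}$; non-integer arguments are rounded
down. A function is \emph{elementary} if it is bounded by a fixed number of
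iterated exponentials. The class \Tower\ consists of the problems decidable in
time $\tow(e(n))$ for some elementary $e$, and hardness refers to reductions
computable in elementary time \cite{Schmitz}.

Let $K$ be a finite field of characteristic $p$. Spans, linear independence and
degrees of elements always refer to the prime field $\F_p$. We use two standard
properties of the trace $\Tr:K\to\F_p$ (see \cite{LN}). First, $\Tr(z)=0$ if and
only if $z=w^p-w$ for some $w\in K$. Second, the bilinear form
$(x,y)\mapsto\Tr(xy)$ is non-degenerate. Thus, if
$S^\perp=\{y:\Tr(zy)=0\text{ for all }z\in S\}$, the span of any $S\subseteq K$
equals $(S^\perp)^\perp$.

\section{Fields of Fixed Characteristic}

In this section we fix a prime $p$, on which hidden constants may depend. The
lower bound needs a short formula defining a set that is very large, yet much
smaller than the field. The first property gives room for a computation. The
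second allows us to encode any relation on the set by a single field element. We
construct such a set first and then use it to simulate a Turing machine.

\subsection{Defining Large Sets with Short Formulas}

Let $K$ be a finite field of characteristic $p$ and let $t\in K$. We define
subspaces of $K$ by
\[
V_0=\F_p+\F_p\,t,\qquad
V_{k+1}=\operatorname{span}\{u/v: u,v\in V_k,\ v\neq0\}.
\]
Since $1\in V_k$ for all $k$, we have $V_k\subseteq V_{k+1}$. The following
formulas mirror this definition.
\begin{eqnarray*}
tr_0(z)&:=&\exists w\,(w^p-w=z)\\
in_0(x,t)&:=&\exists u\exists v\,(u^p=u\land v^p=v\land x=u+vt)\\
both_k(u,v,t)&:=&\forall x\,\big((x=u\lor x=v)\to in_k(x,t)\big)\\
perp_k(y,t)&:=&\forall u\forall v\forall z\,
 \big((both_k(u,v,t)\land v\neq0\land u=vz)\to tr_0(zy)\big)\\
in_{k+1}(x,t)&:=&\forall y\,\big(perp_k(y,t)\to tr_0(xy)\big)
\end{eqnarray*}
Here $perp_k$ says that $y$ is orthogonal to every ratio of elements of $V_k$,
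and $in_{k+1}$ says that $x$ is orthogonal to every such $y$. The purpose of
$both_k$ is to test $u$ and $v$ with one copy of $in_k$.

\begin{lem}\label{lem:in}
In every finite field of characteristic $p$, the formula $in_k(x,t)$ holds if
and only if $x\in V_k$. It has length $O(k+1)$ and uses seven variables.
\end{lem}

\begin{proof}
The first claim follows by induction from the two properties of the trace. The
formula $in_{k+1}$ consists of one copy of $in_k(x,t)$, with no variable renamed,
and a fixed number of additional symbols.
\end{proof}

Let us now see how fast these spaces grow. Let $W_h$ be the span of
$1,t,\ldots,t^h$. We will show that if $V_k$ contains a multiple of $W_h$, then
$V_{k+1}$ contains a multiple of $W_{p^h}$. The reason is that, by partial
fractions, a rational function of huge degree can be a sum of rational functions
of small degree. Set $h_0=1$ and $h_{k+1}=p^{h_k}$, so that $h_k\ge\tow(k)$. Also
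set $b_0=p^2$ and $b_{k+1}=p^{b_k^2}$.

\begin{lem}\label{lem:growth}
Let $d$ be the degree of $t$.
\begin{enumerate}
\item $|V_k|\le b_k$.
\item If $k=0$ or $d>h_{k-1}$, then $cW_{h_k}\subseteq V_k$ for some $c\neq0$.
\item If $d\le h_k$, then $V_k=\F_p(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Item 1 holds because $V_{k+1}$ is spanned by at most $|V_k|^2$ elements.

We prove item 2 by induction, starting from $V_0=W_1$. Put $h=h_k$ and assume
$d>h$. By induction $cW_h\subseteq V_k$. The factor $c$ cancels in ratios, so
$V_{k+1}$ contains $f(t)/g(t)$ for all $f,g\in\F_p[T]$ of degree at most $h$ with
$g\ne0$; note that $g(t)\neq0$ because $d>h$. The polynomial $G=T^{p^h}-T$ is a
product of distinct irreducible polynomials $g_1,\ldots,g_r$, each of degree at
most $h$. Hence every $f\in\F_p[T]$ of degree at most $p^h$ has an expansion
\[
\frac fG=a+\sum_{i=1}^r\frac{f_i}{g_i},\qquad a\in\F_p,\quad\deg f_i<\deg g_i .
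\]
When we substitute $t$, every term on the right lies in $V_{k+1}$. Therefore
$G(t)^{-1}W_{p^h}\subseteq V_{k+1}$.

For item 3, let $j\le k$ be least with $d\le h_j$. Item 2 applies to $j$, and
$W_{h_j}=\F_p(t)$. Since $V_j\subseteq\F_p(t)$, equality holds, and the later
spaces are the same.
\end{proof}

Next we encode relations. Consider the formula
\[
rel(a,a',y,r,s):=\exists z\,\big(z\cdot(s-a-ra')=y\land tr_0(z)\big).
\]
The parameter $r$ packs a pair into one element. The parameter $s$ makes the
resulting elements linearly independent after inversion, and $y$ then selects
any subset of them.

\begin{lem}\label{lem:code}
Let $V\subseteq K$ with $|V|\le b$, and suppose that
$|K|>b^4+b^2(p^{b^2}+1)$. There exist $r,s\in K$ such that for every
$R\subseteq V\times V$ there is $y\in K$ with
$R=\{(a,a')\in V\times V: rel(a,a',y,r,s)\}$.
\end{lem}

\begin{proof}
The map $(a,a')\mapsto a+ra'$ is injective on $V\times V$ for all but at most
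$b^4$ values of $r$. Fix a good $r$, let $A$ be the image, and let
$N=|A|\le b^2$. For each non-zero vector $(c_e)\in\F_p^A$ the rational function
$\sum_{e\in A}c_e/(T-e)$ has a pole, so it is non-zero. Its numerator has degree
less than $N$. Thus at most $Np^N$ elements outside $A$ are zeros of one of these
functions, and there is $s\notin A$ for which the elements $1/(s-e)$, $e\in A$,
are linearly independent. By non-degeneracy, the linear maps
$y\mapsto\Tr(y/(s-e))$ are independent too. We can therefore prescribe their
values freely, and we choose $y$ so that they vanish exactly on the image of $R$.
\end{proof}

\subsection{Hardness for Finite and Pseudofinite Fields}

Let $M$ be a deterministic Turing machine that halts on all inputs. At the cost
of a polynomial slowdown we may assume the following. The machine has one tape,
with cells $0,1,2,\ldots$. Cell $0$ contains a marker $\triangleright$ and is
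never visited. An input of length $n\ge1$ occupies cells $1$ to $n$, and the
remaining cells contain the blank symbol $\square$, which does not occur in the
input.

The computation is described by a table $\tab(i,j)$, which gives the contents of
cell $j$ at time $i$, together with the state if the head is there. Its entries
come from a finite set $\Gamma$, and there is a function $\delta$ such that
\[
\tab(i+1,j)=\delta\big(\tab(i,j-1),\tab(i,j),\tab(i,j+1)\big)
\qquad(j\ge1).
\]
We arrange that from the moment $M$ halts, $\tab(i,1)$ is the special symbol
$yes$ or $no$, according to the answer, and that these symbols occur nowhere else.

\begin{lem}\label{lem:sim}
Given an input $I$ of length $n$ and a number $k$, we can construct in time
polynomial in $n+k$ a sentence $\phi_{I,k}$ of length $O(n+k)$ such that:
\begin{enumerate}
\item If $M$ rejects $I$, then $\phi_{I,k}$ is false in every ring.
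\item If $M$ accepts $I$ in fewer than $h_k$ steps and $n<h_k$, then
$\phi_{I,k}$ is true in all sufficiently large finite fields of characteristic
$p$.
\end{enumerate}
\end{lem}

\begin{proof}
The idea is to index the rows and columns of the table by a geometric
progression $f,ft,ft^2,\ldots$ inside $V_k$. The sentence begins with existential
quantifiers for $t,f,r,s,y_D$ and for one variable $y_\gamma$ for each
$\gamma\in\Gamma$. We abbreviate
\[
D(u):=\exists x\,(x=u\land in_k(x,t))\land rel(u,u,y_D,r,s),\qquad
C_\gamma(u,v):=rel(u,v,y_\gamma,r,s).
\]
The rest of the sentence is the conjunction of the following conditions, in
which $u$ and $v$ are universally quantified.
\begin{itemize}
\item[(A)] $D(f)$ and $D(ft)$.
\item[(B)] $C_{\tab(0,j)}(f,ft^j)$ for $j=0,\ldots,n+1$.
\item[(C)] If $D(u)$, $D(ut)$ and $C_\square(f,u)$, then $C_\square(f,ut)$.
\item[(D)] If $D(u)$, then $C_\triangleright(u,f)$ and $\neg C_{no}(u,ft)$.
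\item[(E)] If $u,ut,v,vt,vt^2$ satisfy $D$, then for all
$\alpha,\beta,\gamma\in\Gamma$,
\[
C_\alpha(u,v)\land C_\beta(u,vt)\land C_\gamma(u,vt^2)\to
C_{\delta(\alpha,\beta,\gamma)}(ut,vt).
\]
\item[(F)] If $D(u)$, $D(ut)$ and $\neg D(ut^2)$, then $\neg C_\gamma(u,ft)$ for
all $\gamma\neq yes$.
\end{itemize}
To write (B) in length $O(n)$ we use $\exists u\,(u=f\land\theta_0(u))$, where
$\theta_{n+1}(u):=C_\square(f,u)$ and
\[
\theta_j(u):=C_{\tab(0,j)}(f,u)\land
\exists v\,\big(v=ut\land\exists u\,(u=v\land\theta_{j+1}(u))\big).
\]
The other conditions contain a constant number of copies of $in_k$. So the total
length is $O(n+k)$.

For item 1, suppose that the sentence holds in some ring, fix witnesses, and put
$u_i=ft^i$. Let $m$ be the largest index such that $u_0,\ldots,u_m$ all satisfy
$D$, with $m=\infty$ if there is none. By (A), $m\ge1$. We claim that
\[
C_{\tab(i,j)}(u_i,u_j)\quad\text{holds whenever } i+j\le m .
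\]
For $j=0$ this is (D), and for $i=0$ it follows from (B) and (C). If $j\ge1$ and
$i+1+j\le m$, then the claim for $(i+1,j)$ follows from the claim for row $i$, by
(E) with $u=u_i$ and $v=u_{j-1}$. Now, if $m$ is finite, (F) applied to
$u_{m-1}$ shows that $\tab(m-1,1)=yes$. If $m=\infty$, then (D) shows that
$\tab(i,1)\neq no$ for all $i$, and we know that $M$ halts. In both cases $M$
accepts.

For item 2, put $m=h_k$. Let $K$ be large enough to contain an element $t$ of
degree greater than $m+1$ and to satisfy the hypothesis of Lemma \ref{lem:code}
with $b=b_k$. By Lemma \ref{lem:growth} there is $f\neq0$ such that the elements
$u_i=ft^i$, $0\le i\le m$, lie in $V_k$. The elements $u_0,\ldots,u_{m+1}$ are
distinct. By Lemmas \ref{lem:in} and \ref{lem:code} we can choose the other
witnesses so that $D$ defines $\{u_0,\ldots,u_m\}$ and, on this set,
$C_\gamma(u_i,u_j)$ holds exactly when $\tab(i,j)=\gamma$. Conditions (A) to (E)
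then state true facts about the table, using $n+1\le m$ for (B). Condition (F)
applies only to $u=u_{m-1}$, and $\tab(m-1,1)=yes$.
\end{proof}

\begin{thm}\label{thm:lower}
Let $\mathcal K$ be a class of rings that contains arbitrarily large finite
fields of characteristic $p$, or contains a pseudofinite field of characteristic
$p$. Then the theory of $\mathcal K$ is \Tower-hard. Moreover, there is $c>0$
such that no algorithm decides it in time $O(\tow(cn))$ on sentences of length
$n$.
\end{thm}

\begin{proof}
A sentence that is true in all sufficiently large finite fields of
characteristic $p$ is true in every pseudofinite field of characteristic $p$.
Hence, when $h_k$ exceeds both $|I|$ and the running time of $M$ on $I$, Lemma
\ref{lem:sim} shows that $M$ rejects $I$ if and only if $\neg\phi_{I,k}$ belongs
to the theory of $\mathcal K$. For a problem in \Tower\ we can take $k$ to be an
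elementary function of $|I|$. Since \Tower\ is closed under complement, this
proves hardness.

By the time hierarchy theorem there is a language decidable in time
$O(\tow(n+1))$ but not in time $O(\tow(n))$. For this language we can take
$k=n+O(1)$, so $|\neg\phi_{I,k}|\le an$ for a constant $a$. An algorithm as in the
statement with $c=1/a$ would decide the language in time $O(\tow(n))$.
\end{proof}

\subsection*{Further Consequences}

The spaces $V_k$ also give lower bounds that do not mention algorithms. We begin
with the size of the smallest model.

\begin{cor}\label{cor:model}
For every $k\ge1$ there is a sentence of length $O(k)$ that is true in some
finite field, but in no field with at most $\tow(k)$ elements.
\end{cor}

\begin{proof}
Take the sentence stating that the characteristic is $p$ and that
$\exists t\exists x\,(in_{k+1}(x,t)\land\neg in_k(x,t))$. In a finite model we
have $V_{k+1}\neq V_k$, so $t$ has degree greater than $h_k$ by Lemma
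\ref{lem:growth}(3). To find a model, choose $j\ge k$ with $h_j\ge b_k$ and an
element $t$ of degree greater than $h_j$. Then $|V_j|>b_k\ge|V_k|$. If
$V_{k+1}$ were equal to $V_k$, all later spaces would be equal to it too, which is
a contradiction.
\end{proof}

The theorem of Chatzidakis, van den Dries and Macintyre \cite{CDM} implies that
for each formula $\phi(x,t)$ there is a constant $C_\phi$ with the following
property. In every finite field $K$ and for every $t\in K$, the set defined by
$\phi$ has at most $C_\phi$ or at least $|K|/C_\phi$ elements.

\begin{cor}
For every $k\ge1$ there is a formula $\phi$ of length $O(k)$ for which every
such constant satisfies $C_\phi\ge\tow(k)$.
\end{cor}

\begin{proof}
Take $\phi=in_k$, a field with $|K|>b_kC_\phi$ and an element $t$ of degree
greater than $h_k$. Then $\tow(k)\le|V_k|\le b_k<|K|/C_\phi$.
\end{proof}

Finally, let ACFA be the theory of existentially closed fields with an
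automorphism $\sigma$. It is decidable, and the fixed field of $\sigma$ in any of
its models is pseudofinite \cite{CH99}.

\begin{cor}
The lower bounds of Theorem \ref{thm:lower} hold for ACFA and for each of its
completions of positive characteristic.
\end{cor}

\begin{proof}
Restrict all quantifiers to the fixed field. This increases the length of a
sentence by a constant factor, so Theorem \ref{thm:lower} applies to the class of
fixed fields of the models.
\end{proof}

\section{A Matching Upper Bound}

We now show that no finite field needs to be larger than a tower of linear
height. The proof is an Ehrenfeucht--Fra\"{\i}ss\'e argument. We describe a tuple
by the action of the Frobenius map on the roots of small polynomials, and show
that one round of the game costs only an elementary increase in the meaning of
``small''. In this section all elementary bounds are absolute: they do not depend
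on the fields or on their characteristic.

Besides the Chebotarev bound quoted in Lemma \ref{lem:base}, we use the following
facts. Here $\Omega$ is an algebraically closed field.
\begin{itemize}
\item[(H)] If a closed subset of $\Omega^m$ is defined by $N$ polynomials of
degree at most $d$, where $d\ge1$, its irreducible components have degree at most
$d^N$. An irreducible closed set of degree at most $\Delta$ is the common zero
set of polynomials of degree at most $\Delta$ \cite{Heintz}.
\item[(L)] If $\Omega$ is the algebraic closure of $\F_q$ and $\sigma$ raises
entries to the power $q$, then every matrix in $GL_m(\Omega)$ has the form
$g^{-1}\sigma(g)$ \cite{Lang}.
\item[(W)] If $q>4\Delta^2$, an absolutely irreducible affine curve of degree at
most $\Delta$ defined over $\F_q$ has at least $q-\Delta^2\sqrt q-5\Delta^5$
points over $\F_q$. This is an explicit form of Weil's bound \cite{CM}.
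\end{itemize}

\subsection{Roots of Small Polynomials}

An integer polynomial has \emph{size at most $s$} if its number of variables,
its total degree and the absolute values of its coefficients are at most $s$. We
always assume $s\ge2$. For a tuple $\bar a$ of at most $s$ elements of $\Omega$,
let $Z_s(\bar a)$ be the set of roots of the non-zero polynomials $f(\bar a,T)$,
where $f$ ranges over the integer polynomials of size at most $s$. This set
contains the entries of $\bar a$, and its cardinality is elementary in $s$.

We need quantifier elimination for algebraically closed fields in a form that is
uniform in the characteristic. The argument is standard, and we include it for
the sake of the bounds.

\begin{lem}\label{lem:acf}
There is an elementary function $E$ such that, for every formula
$\theta(\bar x,y)$ of length at most $s$:
\begin{enumerate}
\item There is a Boolean combination of polynomial equations of size at most
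$E(s)$ that is equivalent to $\theta$ in all algebraically closed fields.
\item If $\{y\in\Omega:\theta(\bar a,y)\}$ is finite, then it is contained in
$Z_{E(s)}(\bar a)$. In particular, its cardinality is elementary in $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to prenex form. It suffices to eliminate $\exists T$ from a conjunction of
equations $f_i=0$ and inequations $g_j\neq0$. Let $d\ge2$ bound the degrees of
these polynomials and the logarithms of the sums of the absolute values of their
coefficients. Fix values for the other variables.

If all $f_i$ vanish identically, there is a solution exactly when no $g_j$ does.
Otherwise the greatest common divisor of the $f_i$ is already that of at most
$d+1$ of them, and it has at most $d$ roots. So there is no solution if and only
if, for some set of at most $d+1$ of the $f_i$, not all zero, and some product
$g$ of at most $d$ of the $g_j$, the polynomial $g^d$ lies in the ideal generated
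by that set. Multipliers of degree $d^{O(1)}$ suffice, so this is the solvability
of a linear system of order $d^{O(1)}$. Solvability is determined by the
vanishing of minors, in any field. Thus one elimination replaces $d$ by
$d^{O(1)}$, whatever the number of polynomials. We start with $d=O(s)$ and
perform at most $s$ eliminations, which proves item 1.

For item 2, note that each equation given by item 1 has the same truth value at
all $y\notin Z_{E(s)}(\bar a)$, and that there are infinitely many such $y$.
\end{proof}

By considering coordinate projections, item 2 extends to finite definable sets of
tuples. It also shows that finiteness of a definable set can be expressed by a
formula of elementary length, namely by bounding the number of its elements.

Let $K,K'$ be finite fields with algebraic closures $\Omega,\Omega'$, and let
$\sigma(x)=x^{|K|}$ and $\sigma'(x)=x^{|K'|}$. For $\bar a\in K^k$ and
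$\bar b\in K'^k$ we write $(K,\bar a)\sim_s(K',\bar b)$ if there is a bijection
$\iota:Z_s(\bar a)\to Z_s(\bar b)$ such that:
\begin{itemize}
\item $\iota(\bar a)=\bar b$ and $\iota\circ\sigma=\sigma'\circ\iota$;
\item $f(\bar z)=0$ if and only if $f(\iota(\bar z))=0$, for every polynomial $f$
of size at most $s$ and every tuple $\bar z$ over $Z_s(\bar a)$.
\end{itemize}
This is an equivalence relation. By Lemma \ref{lem:acf}, $\iota$ preserves the
truth in $\Omega$ and $\Omega'$ of every formula $\theta$ with $E(|\theta|)\le s$.

\subsection{One Round of the Game}

Suppose that a new element is chosen in $K$. Together with the roots that depend
on it, it gives a point of an algebraic set of dimension at most one. If this
point is one of finitely many special points, $\iota$ already tells us how to
answer. Otherwise it singles out a curve. We transfer the curve to the other
field and find an answer on it by Weil's bound.

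\begin{lem}\label{lem:round}
There is an elementary function $F$ with the following property. Suppose that
$k<s$, that $\bar a\in K^k$, that $(K,\bar a)\sim_{F(s)}(K',\bar b)$ and that
$|K'|\ge F(s)$. Then for every $a\in K$ there is $b\in K'$ with
$(K,\bar a,a)\sim_s(K',\bar b,b)$.
\end{lem}

\begin{proof}
Call a formula \emph{short} if its length is elementary in $s$. We will use a
fixed number of constructions of short formulas, and take $F(s)$ large enough for
all of them. Let $\iota$ witness $(K,\bar a)\sim_{F(s)}(K',\bar b)$.

List $Z_s(\bar a,a)$ as $\bar w=(w_1,\ldots,w_m)$ with $w_1=a$. There is a
permutation $\pi$ of the coordinates, fixing the first, with
$\sigma(\bar w)=\pi(\bar w)$. Let $\Theta_0(\bar x,\bar v)$ be a short formula
saying that $\bar v$ lists $Z_s(\bar x,v_1)$ without repetition, and that the
entries of $(\bar x,\bar v)$ satisfy exactly the same equations of size at most
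$s$ as those of $(\bar a,\bar w)$. Let $\Theta$ be the conjunction of the formulas
$\Theta_0(\bar x,\pi^j(\bar v))$ for $0\le j<m!$. Let $X\subseteq\Omega^m$ and
$X'\subseteq\Omega'^m$ be the sets defined by $\Theta(\bar a,\cdot)$ and
$\Theta(\bar b,\cdot)$.

The maps $\tau=\pi^{-1}\sigma$ and $\tau'=\pi^{-1}\sigma'$ are homeomorphisms for
the Zariski topology, and they map $X$ and $X'$ onto themselves. We have
$\bar w\in X$, since $\pi^j(\bar w)=\sigma^j(\bar w)$, and $\tau(\bar w)=\bar w$.
It suffices to find a fixed point $\bar w'\in X'$ of $\tau'$. Indeed, then
$b=w'_1$ lies in $K'$, and $w_i\mapsto w'_i$ is the required bijection.

\medskip\noindent\emph{The curves of $X$.}
The projection of $X$ to the first coordinate has finite fibers. So the closure
of $X$ is a finite union of points and irreducible curves, and we call the latter
the curves of $X$. All but finitely many points of each curve lie in $X$. A point
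of $X$ is \emph{regular} if it lies on exactly one curve of $X$. Only finitely
many points of $X$ are not regular. The same applies to $X'$.

We claim that there is a short formula $\rho(\bar x,\bar v,\bar v')$ which says,
in both $\Omega$ and $\Omega'$, that $\bar v$ and $\bar v'$ are regular points on
the same curve of the set defined by $\Theta(\bar x,\cdot)$. By Lemma
\ref{lem:acf}(1), each curve is a component of a closed set defined by equations
of elementary size. By (H), its degree is at most some elementary $\Delta$, and
it is the zero set of polynomials of degree at most $\Delta$. Such a zero set can
be described by $\binom{m+\Delta}{m}$ polynomials, so a short formula can
quantify over these zero sets by quantifying over coefficients. The curves are
exactly the minimal ones among those that are infinite and have only finitely
many points outside the set defined by $\Theta$. Since finiteness is expressible,
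the claim follows.

\medskip\noindent\emph{Case 1: $\bar w$ is not regular.}
The non-regular points form a finite set defined over $\bar a$ by a short
formula. So the entries of $\bar w$ lie in $Z_{F(s)}(\bar a)$. The point
$\bar w'=\iota(\bar w)$ lies in $X'$ because $\iota$ preserves $\Theta$. It is
fixed by $\tau'$ because $\iota$ commutes with the Frobenius maps.

\medskip\noindent\emph{Case 2: $\bar w$ is regular.}
Let $C$ be its curve. Since $\tau$ permutes the curves and fixes $\bar w$, we
have $\tau(C)=C$. The first coordinates of the regular points on $C$ form an
infinite definable subset of $\Omega$, hence a cofinite one. By Lemma
\ref{lem:acf}(2), applied with $\rho$, its complement has at most $e$ elements,
for some elementary $e$. One of $T^{e+1}-1$ and $T^{e+2}-1$ is separable. So there
is a regular point $P$ on $C$ whose first coordinate is a root of their product.
The points of $X$ with such a first coordinate form a finite set, defined over
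$\bar a$ by a short formula. Hence the entries of $P$ lie in $Z_{F(s)}(\bar a)$.

Now $\rho(\bar a,P,\tau(P))$ holds. Putting $P'=\iota(P)$, we obtain
$\rho(\bar b,P',\tau'(P'))$. So the curve $C'$ of $X'$ through $P'$ satisfies
$\tau'(C')=C'$.

By (L) there is $g\in GL_m(\Omega')$ with $g^{-1}\sigma'(g)=\pi^{-1}$. As maps
on $\Omega'^m$ this means $g\circ\tau'=\sigma'\circ g$. Thus $g(C')$ is invariant
under $\sigma'$, so it is an absolutely irreducible curve defined over $K'$, of
degree at most $\Delta$. Its points over $K'$ correspond to the fixed points of
$\tau'$ on $C'$. By Lemma \ref{lem:acf}(2), the number of points of
$C'\setminus X'$ is elementary in $s$. Since $|K'|\ge F(s)$, (W) gives more fixed
points than this, and one of them lies in $X'$.
\end{proof}

\subsection{Small Models}

It remains to find a small field with which to start the game. We write
$K\sim_sK'$ when the tuples are empty.

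\begin{lem}\label{lem:base}
Let $p$ be a prime and $s\ge2$.
\begin{enumerate}
\item If $m\equiv m'\pmod{s!}$, then $\F_{p^m}\sim_s\F_{p^{m'}}$.
\item There is a prime $\ell$, bounded by an elementary function of $s$, such
that $\F_{p^m}\sim_s\F_{\ell^m}$ for all $m\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
In characteristic $p$ all elements of $Z_s$ have degree at most $s$. So the two
Frobenius maps in item 1 agree on $Z_s$, and we can take $\iota$ to be the
identity.

For item 2, let $A$ be the set $Z_s$ in characteristic zero, and let $L=\Q(A)$.
This is a Galois extension of degree at most $|A|!$. Each $z\in A$ has absolute
value at most $s+1$, and $s!\,z$ is an algebraic integer. Consider all non-zero
numbers $(s!)^sf(\bar z)$, where $f$ has size at most $s$ and $\bar z$ is a tuple
over $A$. Let $N$ be $s!$ times the product of the absolute values of their norms.
Then $N$ is a positive integer, elementary in $s$. If $p$ divides $N$, we take
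$\ell=p$.

Suppose that $p\nmid N$, and let $\mathfrak p$ be a prime of $L$ above $p$.
Reduction modulo $\mathfrak p$ is defined on $A$ and preserves all equations and
inequations of size at most $s$. In particular it is injective on $A$. Every
non-zero polynomial of size at most $s$ in one variable keeps its degree modulo
$p$, so the image of $A$ is the set $Z_s$ of characteristic $p$. Under this
bijection, $x\mapsto x^p$ corresponds to a Frobenius element
$\gamma\in\operatorname{Gal}(L/\Q)$ at $\mathfrak p$. It therefore suffices to
find a small prime $\ell\nmid N$ such that $\gamma$ is also a Frobenius element at
some prime above $\ell$.

Adjoin to $L$ a primitive root of unity of order $4N$, obtaining a Galois
extension $L'$ of $\Q$ in which every prime divisor of $N$ ramifies. Extend
$\gamma$ to $L'$. The discriminant $d_{L'}$ is elementary in $s$, because $L'$
has elementary degree and has an integral primitive element whose conjugates have
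elementary absolute value. By the theorem of Lagarias, Montgomery and Odlyzko
\cite{LMO}, there is an absolute constant $c$ such that each conjugacy class of
$\operatorname{Gal}(L'/\Q)$ is the Frobenius class of some prime
$\ell\le2|d_{L'}|^c$ that is unramified in $L'$. For the class of our extension
of $\gamma$, this prime is as required.
\end{proof}

\begin{thm}\label{thm:upper}
There are constants $C_1,C_2$ such that the following holds for every sentence
$\phi$ of length $n$. If $\phi$ is true in a finite field $K$ with
$|K|\ge\tow(C_1n)$, then it is true in arbitrarily large finite fields, and also
in a field $K'$ with $\tow(C_1n)\le|K'|\le\tow(C_2n)$. If $K$ has characteristic
$p$, these fields can be chosen of characteristic $p$, with the upper bound
replaced by $p^{\tow(C_2n)}$.
\end{thm}

\begin{proof}
We may assume that $F(s)\ge s$ in Lemma \ref{lem:round}. Put $s_0=2^n$ and
$s_{i+1}=F(s_i)$. Since $F$ is elementary, $s_n\le\tow(C_1n)$ for a suitable
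$C_1$. Every atomic subformula of $\phi$ is an equation of size at most $s_0$.

Suppose that $K\sim_{s_n}K'$ and that both fields have at least $s_n$ elements.
By Lemma \ref{lem:round}, used in both directions, the second player in the
$n$-round Ehrenfeucht--Fra\"{\i}ss\'e game can ensure that after $i$ rounds the
chosen tuples are related by $\sim_{s_{n-i}}$. They then satisfy the same
equations of size at most $s_0$. Hence $K$ and $K'$ agree on $\phi$.

Write $K=\F_{p^m}$ and let $\ell$ be the prime of Lemma \ref{lem:base} for
$s=s_n$, or let $\ell=p$ if the characteristic is to be kept. Then $\phi$ is true
in $\F_{\ell^{m'}}$ for every $m'\ge\tow(C_1n)$ with $m'\equiv m\pmod{s_n!}$. The
least such $m'$ gives the stated bounds.
\end{proof}

\begin{cor}\label{cor:main}
The theory of finite fields is \Tower-complete. There are constants $c,C>0$ such
that it is decidable in time $\tow(Cn)$ but not in time $O(\tow(cn))$. The same is
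true of the theory of pseudofinite fields and, for each prime $p$, of the theories
of finite and of pseudofinite fields of characteristic $p$.
\end{cor}

\begin{proof}
The lower bounds are Theorem \ref{thm:lower}. By Theorem \ref{thm:upper}, a
sentence holds in some finite field if and only if it holds in one with at most
$\tow(C_2n)$ elements. It holds in some pseudofinite field if and only if it holds
in a field whose size is between $\tow(C_1n)$ and $\tow(C_2n)$. Evaluating it in a
field with $q$ elements takes time $q^{O(n)}$, so both tests take time
$\tow(O(n))$. For fixed characteristic we use the last sentence of Theorem
\ref{thm:upper}.
\end{proof}

\section{Conclusions and Open Problems}

Both the time needed to decide the theory of finite fields and the size of the
smallest field satisfying a sentence are, in the worst case, towers of height
$\Theta(n)$. So no refinement of Galois stratification can be elementary, even
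in characteristic two.

Our lower bound depends on keeping the characteristic fixed while the field
grows. It says nothing about the theory of the prime fields $\F_p$, or about
pseudofinite fields of characteristic zero, and we leave open whether these
theories are elementary. Another natural question is the exact number of
exponentials needed when the number of quantifier alternations is fixed. Each
level of our construction spends a constant number of alternations, and we have
not tried to minimize this constant.

\end{document}
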